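\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\rm Definition}
\newtheorem{example}[theorem]{\rm Example}
\newtheorem{remark}[theorem]{\rm Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Face}{\mathrm{Face}}
\newcommand{\Hinge}{\mathrm{Hinge}}
\newcommand{\Bulk}{\mathrm{Bulk}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
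\title[Hinge states for interacting fermions]
{Topological invariants and hinge states for interacting fermions on a three-dimensional lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fermions on a three-dimensional lattice with conserved charge and short-range interactions of arbitrary strength are studied, with or without odd time-reversal symmetry.
For a short-range entangled bulk state with a crystalline symmetry, invariants of the bulk, the faces and the hinges are defined, and the bulk-hinge correspondence of helical and chiral second-order topological insulators is proved.
If the bulk invariant is non-trivial on a point symmetry, then the spectral gap of a large symmetric crystal closes, unless each of its faces carries a non-trivial superselection sector.
With time-reversal symmetry the bulk invariant is a homomorphism from the space group to $\Z_2$, and every such homomorphism occurs for each of the 230 space groups.
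The $\Z_4$ parity indicator is shown to be stable under interactions.
Without interactions, the hinge invariant is the spectral flow of a family of quarter-plane Toeplitz operators.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:1}
The bulk-edge correspondence says that the topology of a gapped bulk forces gapless states on its boundary \cite{Hat93,KRS02}.
Hayashi \cite{Ha18} found a secondary version of it.
He considered periodic Hamiltonians on $\Z^3$ that are gapped in the bulk and on two faces, and showed that these gapped data determine the spectral flow along the hinge where the faces meet.
Other symmetry classes and codimensions are treated in \cite{Ha21}.

Hinge states of this kind can be removed by changing the faces.
A crystalline symmetry that relates different faces can prevent this, and the bulk is then called a second-order topological insulator \cite{BBH17,Sch18a}.
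Its hinge states are chiral in class A and helical in class AII.
The best known helical example is bismuth \cite{Sch18b}.
Polo Ojito, Prodan and Stoiber \cite{OPS24} and Hayashi \cite{Ha25} gave rigorous accounts of such correspondences through equivariant $K$-theory.

These theorems concern one-particle Hamiltonians.
Electrons interact, and interactions are known to destroy some of the invariants of band theory.
In the physical literature, the hinge states above are expected to survive with one exception: they can be gapped out symmetrically if the faces develop topological order, that is, if the faces carry anyons \cite{Ti20,Li22}.
Similar predictions exist for the surfaces of strong and weak topological insulators \cite{WPS13,MEAS16}.
On the mathematical side, many-body indices of two-dimensional (2-D) states have been constructed in class A \cite{BBDF20,KS20,BST25} and in class AII \cite{BBR24}, and Kubota \cite{Ku25} has studied the bulk classification of invertible spin systems with crystalline symmetry.
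These works do not address hinges, or faces with topological order.

In this paper, we prove the expected correspondence for interacting fermions.
Let $M=\Z$ in class A and $M=\Z_2$ in class AII.
The bulk state $\psi$ is assumed to be invariant under a crystalline group $G$, and to be deformable to an atomic state once $G$ is ignored.
To each gapped face $\varphi$ without anyons we attach an element $\I_\Face(\varphi)$ of $M$.
The difference of two such elements is the {\em hinge invariant}.
If it is non-zero, no interaction at the hinge that respects the symmetry class produces a gapped state of that class (Theorem~\ref{hinge}).
The correspondence (Theorem~\ref{main}) is the formula
\begin{equation*}
 \I_\Face(g\varphi)=\chi(g)\,\I_\Face(\varphi)+c(g)\qquad(g\in G).
\end{equation*}
Here $\chi(g)=\pm1$, and $c$ is a cocycle whose class is an invariant of the interacting phase of $\psi$.

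Our main theorem (Theorem~\ref{crystal}) draws the consequence for finite crystals.
Suppose that $c$ is non-trivial on a point symmetry $g$.
Cut $g$-invariant polytopes of growing size out of the bulk, and modify the Hamiltonian near their boundaries in any symmetric way.
Then {\em either the spectral gap tends to zero, or every face carries anyons}.
The interactions need not be small, the boundary terms need not be periodic, and the faces may have irrational slopes.

We also compute the invariants for band insulators.
The hinge invariant is the spectral flow of \cite{Ha18}, or its mod $2$ version (Proposition~\ref{flow}).
In class AII with inversion symmetry, $c$ is given by a parity formula (Theorem~\ref{parity}).
It follows that the $\Z_4$ indicator of \cite{KPVW18} is an invariant of interacting phases.
For each space group $G$, every homomorphism $G\to\Z_2$ occurs as $c$ (Theorem~\ref{all}).
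As a by-product, every time-reversal invariant gapped face of a strong topological insulator carries anyons (Corollary~\ref{strong}).

The basic tool is flux insertion by quasi-adiabatic evolution \cite{HW05,BBDF20}.
Our index of a 2-D layer is modeled on the charge of a $2\pi$-flux \cite{KS20,BST25} and on the Kramers degeneracy of a $\pi$-flux \cite{RVL08,QZ08,BBR24}.
The use of flux insertion to exclude gapped helical edges goes back to \cite{LS09}.
The idea that a loop of states pumps a state of one dimension less is due to Kitaev (see \cite{KS22,Ku25}), and the description of crystalline insulators by homomorphisms to $\Z_2$ comes from \cite{KPVW18,Song19}.
The new analytic ingredient is Proposition~\ref{split}, which splits an index into contributions of distant points.
Between these points it needs no assumption on the entanglement of the state, only the gap.
This is why arbitrary gapped hinges and faces can be treated.

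The word ``anyon'' refers here to a localized excitation in a non-trivial superselection sector (Definition~\ref{anyon}), and braiding is not computed.
We do not prove that an interacting hinge with zero invariant can be gapped.
Integer-valued mirror Chern numbers are not treated.

Sect.~\ref{sec:2} collects the facts we need on locality and gapped states.
In Sect.~\ref{sec:3}, the index of a planar wall is defined and a conservation law is proved for it.
Sect.~\ref{sec:4} contains the invariants and the correspondence.
Band insulators are treated in Sect.~\ref{sec:5}.

\section{Preliminaries}
\label{sec:2}
In this section, we fix the setting and recall some standard estimates.
We write $O(r^{-\infty})$ for a quantity bounded by $C_n(1+r)^{-n}$ for every $n$.

\subsection{Lattice fermions and locality}
\label{sec:2.1}
Let $\Lambda\cong\Z^3$ be a lattice in the Euclidean space $\R^3$, let $V$ be a finite dimensional Hermitian space, and let $\A$ be the CAR algebra of $l^2(\Lambda;V)$.
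The number operator at the site $x$ is denoted by $q_x$.
An element has {\em charge} $n$ if the gauge group $U(1)$ acts on it by $e^{in\theta}$, and is {\em neutral} if $n=0$.
The {\em stack} $\omega\otimes\omega'$ of two gauge invariant states is their product state on the CAR algebra of $l^2(\Lambda;V\oplus V')$.

We treat two symmetry classes at once.
In {\em class A} there is no further structure, and $M=\Z$.
In {\em class AII}, each space $V$ carries an antiunitary $\Theta$ with $\Theta^2=-1$, and $M=\Z_2$.
The antilinear automorphism of $\A$ induced by $\Theta$ is denoted by $\tau$.
Conditions involving $\Theta$ or $\tau$ are imposed in class AII only.

Let $E_{x,r}$ be the trace preserving conditional expectation onto the algebra of the ball of radius $r$ about $x$, and set
\[
 \|A\|_{n,x}=\|A\|+\sup_{r\ge0}\,(1+r)^n\|A-E_{x,r}A\|.
\]
Let $\A_\infty$ be the algebra of elements for which all these norms are finite.
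An {\em interaction} is a family $F=(F_x)_{x\in\Lambda}$ of neutral self-adjoint elements with $\sup_x\|F_x\|_{n,x}<\infty$ for all $n$.
It defines the derivation $\delta_F(A)=\sum_x i[F_x,A]$.
A {\em path} is a family $F(s)$, $0\le s\le1$, of interactions with uniform bounds, which is piecewise continuous for the norm $\sup_x\|F_x\|$.
It is {\em symmetric} if $\tau(F_x(s))=-F_x(s)$.
We use the following consequences of the Lieb--Robinson bounds \cite[Lemmas 2.3, 2.7 and 2.10]{BTW25}.
\begin{itemize}
\item[(L1)] If $A$ or $B$ is even, then
\[
\|[A,B]\|_{n,x}\le C_{n,m}(1+|x-y|)^{-m}\|A\|_{n+m,y}\|B\|_{n+m,x}.
\]
For each $n$ there are $m$ and $C$ with $\|\delta_F(A)\|_{n,x}\le C\|A\|_{m,x}$.
\item[(L2)] A path generates automorphisms $\alpha_{s,t}$ with $\partial_t\alpha_{s,t}=\alpha_{s,t}\delta_{F(t)}$ and $\alpha_{s,s}=\mathrm{id}$.
They satisfy $\|\alpha_{s,t}(A)\|_{n,x}\le b_n(|t-s|)\|A\|_{n,x}$, and $e^{t\delta_F}$ satisfies the same bound for all $t\in\R$.
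The function $b_n$ grows at most polynomially and depends only on the bounds of $F$.
\end{itemize}
We call $\alpha=\alpha_{0,1}$ the automorphism generated by the path.
It commutes with $\tau$ if the path is symmetric.
For $f\colon\Lambda\to[0,1]$, we write $\alpha^f$ for the automorphism generated by $f(x)F_x(s)$, and $\alpha^Y$ if $f$ is the indicator function $1_Y$.
An automorphism $\rho$ is {\em controlled} if it commutes with the gauge group and $\|\rho^{\pm1}(A)\|_{n,x}\le C_n\|A\|_{n,x}$ for all $n$, $x$ and $A$.

Let $d\colon\Lambda\to[0,\infty]$ be $1$-Lipschitz.
For linear maps $\Phi,\Phi'$ from $\A_\infty$ to $\A$ or to $\C$, we write $\Phi\approx\Phi'$ {\em with weight} $d$ if for each $n$ there are $m$ and $C$ such that
\[
 \|\Phi(A)-\Phi'(A)\|\le C(1+d(x))^{-n}\|A\|_{m,x}\qquad(x\in\Lambda,\ A\in\A_\infty).
\]
We say {\em away from} $S$ if $d=\dist(\cdot,S)$, and {\em in} $Y$ if $d=\dist(\cdot,Y^c)$.
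If the relation holds with finitely many weights, it holds with their maximum.
It is preserved by composition with controlled automorphisms.

\begin{lemma}\label{duhamel}
Let $\omega$ be a state. All relations below are with the same weight $d$.
\begin{itemize}
\item[(1)] If $\|F_x\|=O(d(x)^{-\infty})$, then $\delta_F\approx0$.
If $|\omega([F_x,A])|\le O(d(x)^{-\infty})\|A\|$ for all $A$, then $\omega\circ\delta_F\approx0$.
\item[(2)] If $\delta_{F(s)}\approx\delta_{F'(s)}$ uniformly in $s$, then $\alpha\approx\alpha'$ and $\alpha^{-1}\approx\alpha'^{-1}$.
\item[(3)] If $\omega\circ\delta_{F(s)}\approx0$ uniformly in $s$, then $\omega\circ\alpha\approx\omega$.
\end{itemize}
\end{lemma}
\begin{proof}
For (1), use the hypothesis for the terms $F_y$ with $|y-x|\le d(x)/2$ and (L1) for the others.
Parts (2) and (3) follow from (L2) and the identities
\[
 \alpha-\alpha'=\int_0^1\alpha_{0,s}(\delta_{F(s)}-\delta_{F'(s)})\alpha'_{s,1}\,ds,\qquad
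 \alpha-\mathrm{id}=\int_0^1\delta_{F(s)}\alpha_{s,1}\,ds,
\]
together with $\alpha^{-1}-\alpha'^{-1}=\alpha^{-1}(\alpha'-\alpha)\alpha'^{-1}$.
\end{proof}

\subsection{Gapped states}
\label{sec:2.2}
\begin{definition}
A gauge invariant and $\tau$-invariant state $\omega$ is {\em gapped} if there are $\Delta>0$ and an interaction $h$ with $\tau(h_x)=h_x$ such that
\[
 -i\,\omega(A^*\delta_h(A))\ge\Delta\bigl(\omega(A^*A)-|\omega(A)|^2\bigr)\qquad(A\in\A_\infty).
\]
We call $(\omega,h)$ a {\em gapped system}.
\end{definition}
Let $\Omega$ be the cyclic vector of the GNS representation, and let $H$ be the generator of the dynamics with $H\Omega=0$.
The definition says that $\Ker H=\C\Omega$ and that the rest of the spectrum lies in $[\Delta,\infty)$.
Since $e^{itH}$ belongs to the weak closure of $\A$ \cite[Proposition 5.3.19]{BR97}, the representation is irreducible.

An {\em atomic} state is the quasi-free state of an on-site projection $\bigoplus_xP_x$ commuting with $\Theta$.
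It is gapped with $h_x=n_x$, the number of particles plus the number of holes at $x$.
If $(\omega,h)$ is gapped and $\alpha$ is controlled and commutes with $\tau$, then $(\omega\circ\alpha,\alpha^{-1}(h))$ is gapped.

Fix a {\em filter}, that is, a real even Schwartz function $w$ of integral one whose Fourier transform is supported in $(-\Delta,\Delta)$.
Set
\[
 \overline A=\int w(t)e^{t\delta_h}(A)\,dt,\qquad
 \W(A)=-\int\mathrm{sgn}(t)\Bigl(\int_{|t|}^\infty w\Bigr)e^{t\delta_h}(A)\,dt .
\]
By (L2) both maps are bounded for each norm $\|\cdot\|_{n,x}$, uniformly in $x$, and
\begin{equation}\label{filter}
 \overline A\,\Omega=\omega(A)\Omega,\quad A-\overline A=\W(\delta_hA),\quad
 \|\W(A)\Omega\|\le C\|A\Omega\|,\quad \tau\W=-\W\tau .
\end{equation}
Replacing $h_x$ by $\overline{h_x}-\omega(h_x)$ does not change $\delta_h$.
So we always assume that $h_x\Omega=0$.
Then $HA\Omega=\sum_xh_xA\Omega$ on the core $\A_\infty\Omega$.
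Pairing with this core, we see that
\begin{equation}\label{energy}
 \textstyle\sum_x\|h_x\xi\|<\infty\quad\text{implies}\quad \xi\in D(H)\ \text{ and }\ H\xi=\sum_xh_x\xi .
\end{equation}

A sequence of gapped systems or controlled automorphisms is {\em bounded} if $V$, $\Delta$ and all the constants can be chosen independently of the index.
We then use one filter for the whole sequence.
Convergence means weak$^*$ convergence of states, norm convergence of each $h_x$ and each $\rho^{\pm1}(A)$, and pointwise convergence of indicator functions of sets.
A subset of $\A$ that is bounded for $\|\cdot\|_{1,0}$ is relatively compact.
Hence every bounded sequence has a convergent subsequence, and the limit satisfies the same bounds.
By the Arzel\`a--Ascoli theorem, this also holds for the translates of a path.
Convergence of generators implies convergence of the generated automorphisms, by the first identity in the proof of Lemma~\ref{duhamel}.
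An object {\em seen from} $p\in\Lambda$ is its translate by $-p$.

\begin{lemma}\label{cluster}
Let $(\omega_R,h_R)$ be a bounded sequence of gapped systems, and let $p_{1,R},\dots,p_{m,R}$ be sites whose mutual distances tend to infinity.
Suppose that $\omega_R$ seen from $p_{j,R}$ converges to $\varphi_j$.
For even $A_j\in\A$, let $A_{j,R}$ be its translate by $p_{j,R}$.
Then $\omega_R(A_{1,R}\cdots A_{m,R})\to\prod_j\varphi_j(A_j)$.
\end{lemma}
\begin{proof}
We may assume that the $A_j$ have finite support.
Let $A=A_{m,R}$, and let $B$ be the product of the other factors.
Take a Schwartz function $f$ such that $\int f(t)e^{it\lambda}dt$ lies in $[0,1]$, vanishes for $\lambda\le0$ and equals one on $[\Delta,E]$.
Then $A'=\int f(t)e^{t\delta_{h_R}}(A)dt$ satisfies $A'^*\Omega_R=0$ and $\|(A-\omega_R(A)-A')\Omega_R\|\le C/E$.
Hence $\omega_R(BA)-\omega_R(B)\omega_R(A)=\omega_R([B,A'])+O(1/E)$.
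Let $R\to\infty$, then $E\to\infty$, and use induction on $m$.
\end{proof}

\begin{lemma}\label{core}
For a gapped system and any non-zero $\xi\in D(H)$, the space $\A_\infty\xi$ is a core for $H$.
\end{lemma}
\begin{proof}
For $B\in\A_\infty$ we have $B\xi\in D(H)$ and $HB\xi=BH\xi-i\delta_h(B)\xi$.
Suppose that $\langle a,B\xi\rangle+\langle b,HB\xi\rangle=0$ for all such $B$.
Then $|\langle b,\delta_h(B)\xi\rangle|\le C\|B\|$.
Integrating along the dynamics gives
$|\langle e^{-itH}b,Be^{-itH}\xi\rangle-\langle b,B\xi\rangle|\le C|t|\|B\|$.
Since $\xi\in D(H)$, it follows that $|\langle e^{-itH}b-b,B\xi\rangle|\le C'|t|\|B\|$.
By irreducibility and Kaplansky's density theorem, $\|e^{-itH}b-b\|=O(|t|)$.
Thus $b\in D(H)$ and $a=-Hb$, so that $(a,b)$ is orthogonal to the whole graph of $H$.
\end{proof}

\subsection{States without anyons}
\label{sec:2.3}
\begin{definition}\label{anyon}
A {\em localized excitation} of a gapped state $\omega$ is a gauge invariant state $\sigma$ with $\sigma\approx\omega$ away from a point.
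It is {\em trivial} if it is given by a density matrix in the GNS representation of $\omega$.
We call $\omega$ {\em anyon-free} if all localized excitations of $\omega$, and of every limit of translates of $\omega$, are trivial.
Otherwise we say that $\omega$ {\em carries anyons}.
\end{definition}

\begin{lemma}\label{free}
Atomic states are anyon-free.
Being anyon-free is preserved by controlled automorphisms commuting with $\tau$, and by limits of translates.
A stack of two gapped states is anyon-free if and only if both of them are.
\end{lemma}
\begin{proof}
A localized excitation $\sigma$ of an atomic state has $\sum_x\sigma(n_x)<\infty$, so it is normal in the Fock representation \cite[Theorem 5.2.14]{BR97}.
Limits of atomic states are atomic.
A controlled automorphism $\alpha$ gives a bijection between the localized excitations of $\omega$ and of $\omega\circ\alpha$, which preserves triviality.
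The same holds for limits, since the translates of $\alpha$ form a bounded family.
The assertion on limits of translates is clear.

Suppose that $\omega$ and $\omega'$ have only trivial excitations.
Let $\sigma$ be a localized excitation of $\omega\otimes\omega'$, with GNS vector $\eta$.
Its restrictions to the two factors are normal.
If $A$ is an even or odd element of one factor and $B$ belongs to the other, then $\|BA\eta\|\le\|A\|\|B\eta\|$, because $\sigma$ is even.
Hence the GNS representation of $\sigma$ restricts to a multiple of the given irreducible representation on each factor.
It is therefore a multiple of their graded tensor product, and $\sigma$ is trivial.
Conversely, if $\sigma$ is a localized excitation of $\omega$, then $\sigma\otimes\omega'$ is one of $\omega\otimes\omega'$, and $\sigma$ is trivial whenever $\sigma\otimes\omega'$ is.
Both arguments apply to limits of translates after passing to a subsequence.
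\end{proof}
In particular, a gapped state is anyon-free if it is {\em invertible}, that is, if its stack with another gapped state is obtained from an atomic state by a symmetric path.

\section{Flux Insertion and the Index of a Wall}
\label{sec:3}
In this section, we attach an element of $M$ to an anyon-free state whose charge fluctuates only near a plane.
We then show that these elements add up to zero at every gapped junction.

\subsection{The index of an automorphism}
\label{sec:3.1}
Let $\omega$ be a gapped state.
In its GNS representation, the gauge group is implemented by $e^{i\theta Q}$ with $Q\Omega=0$.
In class AII, $\tau$ is implemented by an antiunitary $\TT$ with $\TT\Omega=\Omega$, $\TT Q=Q\TT$ and $\TT^2=(-1)^Q$.

A controlled automorphism $\rho$ is {\em admissible} if $\tau\rho\tau^{-1}=\rho^{-1}$.
Suppose that an admissible $\rho$ is implemented by a unitary $U$.
By irreducibility, $U$ is unique up to a phase and changes $Q$ by an integer $n$.
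In class AII, we also have $\TT U\TT^{-1}=\epsilon U^{-1}$ for a scalar $\epsilon$, which does not depend on the phase of $U$.
This relation forces $n=0$, and applying it twice gives $\epsilon=\pm1$.

\begin{definition}
In class A we set $\ind(\omega,\rho)=n$.
In class AII we define $\ind(\omega,\rho)\in\Z_2$ by $\epsilon=(-1)^{\ind(\omega,\rho)}$.
\end{definition}
The index is additive under stacking.
In class AII, put $f(C)=\langle\Omega,CU\Omega\rangle$ and $C^\sharp=\rho\tau(C^*)$.
Then
\begin{equation}\label{sharp}
 f(C^\sharp)=\langle U^{-1}\Omega,\TT C^*\Omega\rangle=\epsilon\langle\TT U\Omega,\TT C^*\Omega\rangle=\epsilon f(C).
\end{equation}
If $\omega$ is anyon-free and $\omega\circ\rho\approx\omega$ away from a point, then the pure state $\omega\circ\rho$ is a vector state.
So $\rho$ is implementable in this case.

\begin{proposition}\label{split}
Let $(\omega_R,h_R,\rho_R)$ be a bounded sequence of gapped systems and implementable admissible automorphisms.
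Suppose that $\omega_R\circ\rho_R\approx\omega_R$ away from $\{p_{1,R},\dots,p_{m,R}\}$, uniformly in $R$, and that the mutual distances of these sites tend to infinity.
Suppose that, seen from $p_{j,R}$, the sequence converges to $(\varphi_j,h_j,\rho_j)$ with $\varphi_j$ anyon-free.
Then, for all large $R$,
\[
 \ind(\omega_R,\rho_R)=\sum_{j=1}^m\ind(\varphi_j,\rho_j).
\]
\end{proposition}
\begin{proof}
In the limit, $\varphi_j\circ\rho_j\approx\varphi_j$ away from $0$, so $\rho_j$ is implemented by a unitary $U_j$.
Put $\xi_j=U_j\Omega_j$ and $\xi_R=U_R\Omega_R$.
The state of $\xi_R$ is $\omega_R\circ\rho_R^{-1}$.
By Lemma~\ref{cluster}, for even $A_j$ we have
\begin{equation}\label{fact}
 \langle\xi_R,A_{1,R}\cdots A_{m,R}\,\xi_R\rangle\longrightarrow\prod_j\langle\xi_j,A_j\xi_j\rangle .
\end{equation}
Let $d_R(x)=\min_j|x-p_{j,R}|$.
Since $\omega_R(h_{R,x}^2)=0$, the hypothesis gives $\|h_{R,x}\xi_R\|=O(d_R(x)^{-\infty})$ uniformly in $R$.
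In the same way $\|h_{j,x}\xi_j\|=O(|x|^{-\infty})$, so $\xi_j\in D(H_j)$ by (\ref{energy}).

Let $\eta>0$.
By Lemma~\ref{core} there is $B_j\in\A_\infty$ with
\[
 \|B_j\xi_j\|=1,\qquad\|B_j\xi_j-\Omega_j\|<\eta,\qquad\|H_jB_j\xi_j\|<\eta .
\]
Taking a Fourier component under the gauge group, we may assume that the charge of $B_j$ is opposite to that of $\xi_j$.
Let $B_R=B_{1,R}\cdots B_{m,R}$ and $\zeta_R=B_R\xi_R$.
The factors of $B_R$ commute up to sign in the limit, so (\ref{fact}) gives $\|\zeta_R\|\to1$.

We estimate $H_R\zeta_R=\sum_xh_{R,x}\zeta_R$.
We have
\[
 \|h_{R,x}\zeta_R\|\le\|[h_{R,x},B_R]\|+\|B_R\|\|h_{R,x}\xi_R\|=O(d_R(x)^{-\infty}).
\]
Hence the sum over $d_R(x)>r$ tends to zero as $r\to\infty$, uniformly in $R$.
By (\ref{fact}), the norm of the sum over $|x-p_{j,R}|\le r$ converges to $\|\sum_{|x|\le r}h_{j,x}B_j\xi_j\|$ as $R\to\infty$, and this is less than $\eta$ for large $r$.
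Thus $\limsup_R\|H_R\zeta_R\|\le m\eta$.
By the gap, there are phases $\lambda_R$ such that
\begin{equation}\label{close}
 \|\Omega_R-\lambda_R\zeta_R\|=O(\eta)\quad\text{for large }R,
\end{equation}
with a constant depending only on $m$ and $\Delta$.

In class A, the vector $\zeta_R$ has charge $\ind(\omega_R,\rho_R)-\sum_j\ind(\varphi_j,\rho_j)$.
For small $\eta$ it is not orthogonal to $\Omega_R$, so this charge is zero.

In class AII, the $B_j$ are neutral.
Let $C_j$ be neutral elements of norm at most one.
By (\ref{close}), (\ref{fact}) and the choice of $B_j$, for large $R$ we have
\begin{align*}
 f_R(C_{1,R}\cdots C_{m,R})
 &=\overline{\lambda_R}\prod_j\langle B_j\xi_j,C_j\xi_j\rangle+O(\eta)\\
 &=\overline{\lambda_R}\prod_jf_j(C_j)+O(\eta),
\end{align*}
again with constants depending only on $m$ and $\Delta$.
The same holds with $C_j^\sharp=\rho_j\tau(C_j^*)$ in place of $C_j$.
The product of the translates of the $C_j^\sharp$ differs from $(C_{1,R}\cdots C_{m,R})^\sharp$ by $o(1)$ in norm.
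Therefore (\ref{sharp}) gives
\[
 \Bigl(\epsilon_R-\prod_j\epsilon_j\Bigr)\prod_jf_j(C_j)=O(\eta).
\]
By Kaplansky's theorem and gauge averaging, we can choose $C_j$ with $|f_j(C_j)|\ge1/2$.
Taking $\eta$ small, we obtain $\epsilon_R=\prod_j\epsilon_j$.
\end{proof}

\subsection{Flux insertion}
\label{sec:3.2}
Let $(\omega,h)$ be a gapped system, and put
\[
 k_{xy}=\W\bigl(i[h_y,q_x]-i[h_x,q_y]\bigr).
\]
These elements are neutral, self-adjoint and $\tau$-invariant.
They satisfy $k_{xy}=-k_{yx}$, $\|k_{xy}\|_{n,x}=O(|x-y|^{-\infty})$ and, by (\ref{filter}), $\sum_yk_{xy}=q_x-\overline{q_x}$.
For $X,Z\subset\Lambda$ we define
\[
 K_x=1_X(x)\sum_{y\notin X}k_{xy},\qquad J_x=1_X(x)q_x-1_Z(x)K_x,\qquad \rho^{X,Z}=e^{2\pi\delta_J}.
\]
The automorphism $\rho^{X,Z}$ is admissible, with bounds independent of $X$ and $Z$.
It inserts a unit of flux along the curve where the boundaries of $X$ and $Z$ meet.
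It depends continuously on $(h,X,Z)$ in the sense of Sect.~\ref{sec:2.2}.

We say that the fluctuations of $\omega$ are {\em confined to} $S\subset\R^3$ if
\[
\|(q_x-\omega(q_x))\Omega\|=O(\dist(x,S)^{-\infty}).
\]
Let $d_X(x)=\max\{\dist(x,X),\dist(x,\Lambda\setminus X)\}$.

\begin{lemma}\label{fluxlemma}
If the fluctuations of $\omega$ are confined to $S$, then $\omega\circ\rho^{X,Z}\approx\omega$ with weight $\max\{\dist(\cdot,S),d_X,d_Z\}$.
The constants depend only on those of the data.
If $X$ is finite, then $\rho^{X,Z}$ is inner and $\ind(\omega,\rho^{X,Z})=0$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{duhamel} three times.
First, $\|K_x\|=O(d_X(x)^{-\infty})$, so $\delta_J\approx\delta_{1_Xq}$ both with weight $d_X$ and away from $Z$.
Since $e^{2\pi\delta_{1_Xq}}=\mathrm{id}$, we get $\rho^{X,Z}\approx\mathrm{id}$ with these two weights.

Second, the antisymmetry of $k$ shows that $1_Xq-K$ and $1_X\overline q$ define the same derivation, which is annihilated by $\omega$ because of (\ref{filter}).
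Hence $\omega\circ\delta_J\approx0$ in $Z$.

Third, $[h_y,q_x]\Omega=h_y(q_x-\omega(q_x))\Omega$.
By (\ref{filter}) and the decay of $k_{xy}$, we get $\|K_x\Omega\|=O(\dist(x,S)^{-\infty})$.
Hence $\omega\circ\delta_J\approx0$ away from $S$.

If $X$ is finite, then $\rho^{X,Z}$ is implemented by the neutral element $U=\exp(2\pi i\sum_xJ_x)$, and $\tau(U)=U^{-1}$.
\end{proof}

\subsection{Walls and junctions}
\label{sec:3.3}
A {\em wall} is an anyon-free gapped state $\varphi$ whose fluctuations are confined to a plane $S$.
Only the direction of $S$ matters here.
A {\em frame} for $S$ is a pair $e=(X,Z)$ of subsets of $\Lambda$ with the following property.
There is a linear map $\ell=(\ell_1,\ell_2)\colon\R^3\to\R^2$, bijective on $S$, such that $X$ coincides with $\{\ell_1>0\}$ beyond a bounded distance from $\{\ell_1=0\}$, and likewise for $Z$ and $\ell_2$.
A frame orients $S$ through $\ell$.
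By Lemma~\ref{fluxlemma}, $\varphi\circ\rho^{X,Z}\approx\varphi$ away from a point, so we can put
\[
 \ind(\varphi;e)=\ind(\varphi,\rho^{X,Z})\in M .
\]

A family of walls is called bounded if the gapped systems are bounded and their fluctuations are confined to $S$ uniformly.
Proposition~\ref{split} with $m=1$ gives the following {\em continuity}: if a bounded sequence of walls converges to a wall, then the indices for a fixed frame are eventually equal to that of the limit.
In particular, the index is constant along bounded continuous families of walls over an interval.
The same proposition, applied to linear interpolations, shows that $\ind(\varphi;e)$ depends neither on the filter nor on $h$.

\begin{lemma}\label{sumrule}
Let $\Sigma\subset\R^3$ be closed, and let $\Psi=(\Psi_1,\Psi_2)\colon\R^3\to\R^2$ be continuous with $\{\Psi_1\ge0\}$ bounded.
Suppose that the zeros of $\Psi$ on $\Sigma$ are $p_1,\dots,p_m$.
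Suppose that near each $p_j$ the set $\Sigma$ is a plane, $\Psi$ is $C^1$, and $d\Psi(p_j)$ is bijective on this plane.
Let $X_R$ coincide with $\{x\mid\Psi_1(x/R)>0\}$ beyond a fixed distance from $R\cdot\{\Psi_1=0\}$, and likewise for $Z_R$ and $\Psi_2$.

Let $(\omega_R,h_R)$, $R\to\infty$, be a bounded sequence of gapped systems whose fluctuations are uniformly confined to $R\Sigma$.
Suppose that, seen from sites $p_{j,R}=Rp_j+O(1)$, the state $\omega_R$ converges to an anyon-free state $\varphi_j$ and $(X_R,Z_R)$ converges to $e_j$.
Then $\sum_j\ind(\varphi_j;e_j)=0$.
\end{lemma}
\begin{proof}
Each $\varphi_j$ is a wall, and $e_j$ is a frame with $\ell=d\Psi(p_j)$.
Let $u(y)$ be the largest of the distances from $y$ to $\Sigma$, $\{\Psi_1=0\}$ and $\{\Psi_2=0\}$.
This continuous function vanishes only at the $p_j$.
It grows linearly near each $p_j$ by transversality, and at infinity because $\{\Psi_1=0\}$ is bounded.
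So $u(y)\ge a\min_j|y-p_j|$ for some $a>0$.
After scaling, the weight in Lemma~\ref{fluxlemma} is at least $a\min_j|x-p_{j,R}|-C$.
Thus Proposition~\ref{split} applies to $\rho^{X_R,Z_R}$ along a subsequence.
The total index is zero because $X_R$ is finite.
\end{proof}

\begin{proposition}\label{frame}
The index $\ind(\varphi;e)$ depends on $e$ only through its orientation, and changes sign with it.
\end{proposition}
\begin{proof}
We may assume that $0\in S$.
Let $e$ be a frame with linear map $\ell$.
Take $p\in S\setminus\{0\}$ and a linear map $\ell'$ that gives the opposite orientation.
The degrees of $\ell$ at $0$ and of $\ell'(\cdot-p)$ at $p$ on the plane $S$ add up to zero.
So there is a continuous $\Psi$ which equals these maps near $0$ and $p$, equals $(-1,0)$ outside a compact set, and has no other zeros on $S$.

Apply Lemma~\ref{sumrule} with $\Sigma=S$ and $\omega_R=\varphi$.
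Take for $X_R$ and $Z_R$ the sets $\{\Psi_i(x/R)>0\}$, modified so as to agree with $e$ on the ball of radius $\sqrt R$ about $0$.
Let $p_R$ be a site nearest to $Rp$.
Along a subsequence, the data seen from $p_R$ converge to some $(\varphi',e')$, which does not depend on $e$.
We obtain $\ind(\varphi;e)=-\ind(\varphi';e')$, which proves the first assertion.
By continuity, $\ind(\varphi';e')=\ind(\varphi;e'+p_R)$ for large $R$, which proves the second.
\end{proof}

For a unit normal $\nu$ of $S$, we write $\ind_\nu(\varphi)$ for the index in a frame such that $(\ell_1,\ell_2,\nu\cdot x)$ are positively oriented coordinates of $\R^3$.
It is additive under stacking.
It vanishes for atomic states, where $k_{xy}=0$.

A {\em symmetry} $g$ is a unitary or antiunitary operator on $l^2(\Lambda;V)$ which maps the fiber at $x$ to the fiber at $gx$, where $x\mapsto gx$ is an isometry preserving $\Lambda$.
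In class AII we require $g$ to be unitary and to commute with $\Theta$.
Let $\varepsilon(g)=1$ for unitary and $\varepsilon(g)=-1$ for antiunitary $g$.
Let $\chi(g)$ be $\varepsilon(g)$ times the determinant of the isometry.
Symmetries act on states and on interactions.
The flux insertion for $(g\varphi,gh,gX,gZ)$ is $g(\rho^{X,Z})^{\varepsilon(g)}g^{-1}$, and $g$ preserves charge.
Hence
\begin{equation}\label{cov}
 \ind_{g\nu}(g\varphi)=\chi(g)\ind_\nu(\varphi).
\end{equation}

Two states are {\em asymptotic along} a half-plane if their difference, seen from $p_R$, tends to zero whenever $p_R$ stays within a bounded distance of the half-plane and its distance from the boundary line tends to infinity.

\begin{proposition}\label{junction}
Let $S_1,\dots,S_m$ be distinct half-planes with a common boundary line, and let their normals $\nu_j$ point in the same sense of rotation about it.
Let $\omega$ be a gapped state whose fluctuations are confined to $\bigcup_jS_j$.
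Suppose that $\omega$ is asymptotic along $S_j$ to a wall $\varphi_j$ on the plane of $S_j$.
Then $\sum_j\ind_{\nu_j}(\varphi_j)=0$.
\end{proposition}
\begin{proof}
A bounded shift of the half-planes is harmless, so we may choose orthonormal coordinates in which the line is the $y_3$-axis.
Apply Lemma~\ref{sumrule} to $\omega_R=\omega$, $\Sigma=\bigcup_jS_j$ and $\Psi(y)=(1-|y|,y_3)$, along a subsequence.
There is one zero on each $S_j$, and the limiting frames all have the same orientation relative to $\nu_j$.
The limiting states are limits of translates of $\varphi_j$ along $S_j$.
They are walls, and they have the index of $\varphi_j$ by continuity.
\end{proof}
Note that $\omega$ itself is not assumed to be anyon-free.

\section{Bulk-Face and Hinge Correspondence}
\label{sec:4}
In this section, we define the invariants of faces, hinges and the bulk, and prove the relation between them.
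We then apply it to finite crystals.

\subsection{Topological invariants for gapped faces}
\label{sec:4.1}
\begin{definition}
A {\em preparation} $\pp$ of a gapped state $\psi$ consists of an atomic state $\psi_a$ on auxiliary orbitals and a symmetric path, generating $\alpha$, such that $\psi_0=(\psi\otimes\psi_a)\circ\alpha$ is atomic.
We call $\psi$ {\em preparable} if it has a preparation.
\end{definition}
This is the usual notion of a stably short-range entangled state in the given symmetry class.
No spatial symmetry is required of $\pp$.

\begin{definition}
A {\em termination} of $\psi$ on $Y\subset\R^3$ is a gapped state $\varphi$, possibly with extra orbitals, such that $\varphi\approx\psi\otimes\psi_1$ in $Y$ and $\varphi\approx\psi_2$ in $Y^c$ for some atomic states $\psi_1$ and $\psi_2$.
A {\em face} is an open or closed half-space $Y$ together with a termination on it.
\end{definition}
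Lemma~\ref{auto} below derives the required decay from assumptions on Hamiltonians.
For a termination $\varphi$ on $Y$, we put $\varphi_\pp=(\varphi\otimes\psi_a)\circ\alpha^Y$.
By Lemma~\ref{duhamel}, this state agrees with an atomic state in $Y$ and with another in $Y^c$.
So its fluctuations are confined to $\partial Y$.

\begin{definition}
For an anyon-free face $\varphi$ with outward normal $\nu$, we set $\I_\Face(\varphi,\pp)=\ind_\nu(\varphi_\pp)$.
\end{definition}
Every half-space carries an anyon-free face, for example $\psi_0\circ(\alpha^Y)^{-1}$.

\begin{proposition}\label{pump}
For two preparations $\pp$ and $\pp'$ of $\psi$, there is an element $\mu(\pp,\pp')$ of $M$ such that
\[
 \I_\Face(\varphi,\pp)-\I_\Face(\varphi,\pp')=\mu(\pp,\pp')
\]
for every anyon-free face $\varphi$ on every half-space.
This element does not change when $(\psi,\pp,\pp')$ is replaced by a limit of its translates.
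\end{proposition}
\begin{proof}
Stacking with atomic states changes no index.
So we may regard both paths as acting on one system, which contains all the auxiliary and extra orbitals.
Put $\beta^f=(\alpha'^f)^{-1}\alpha^f$.
For a half-space $Y$, the state $\psi_0'\circ\beta^Y$ agrees with $\psi_0$ in $Y$ and with $\psi_0'$ in $Y^c$.
It is a wall, and we denote its index for the outward normal by $\mu_Y$.

If $\partial Y_1$ and $\partial Y_2$ are not parallel, Proposition~\ref{junction} applies to the gapped state $\psi_0'\circ\beta^{Y_1\cap Y_2}$.
The two outward normals point in opposite senses of rotation, so $\mu_{Y_1}=\mu_{Y_2}$.
Comparing with a third half-space, we get the same in the parallel case.
Let $\mu$ be the common value.
It is unchanged by translations of $(\psi,\pp,\pp')$, and hence by limits, by continuity.

Let $\varphi$ be an anyon-free face on $Y$, so that $\varphi_\pp=\varphi_{\pp'}\circ\beta^Y$.
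Let $Y_R\subset Y$ be the parallel half-space at depth $R$, and put $\omega_R=\varphi_{\pp'}\circ\beta^{Y_R}$.
For fixed $R$, interpolating $f$ linearly between $1_Y$ and $1_{Y_R}$ gives a bounded continuous family of walls.
So $\ind_\nu(\omega_R)=\I_\Face(\varphi,\pp)$.

Uniformly in $R$, we have $\omega_R\approx\varphi_{\pp'}$ away from $Y_R$ and $\omega_R\approx\psi_0'\circ\beta^{Y_R}$ in $Y$.
Use the first relation at sites of depth at most $R/2$ and the second at the other sites.
It follows that the fluctuations of $\omega_R$ are uniformly confined to $\partial Y\cup\partial Y_R$.
Fix a frame.
Its line $\{\ell=0\}$ meets these planes in two points, and by Lemma~\ref{fluxlemma} we can apply Proposition~\ref{split} with $m=2$ along a subsequence.
The first limit is $\varphi_{\pp'}$.
The second is a limit of translates of the walls $\psi'_0\circ\beta^{Y_R}$.
It is an atomic state composed with a controlled automorphism, so it is a wall, and its index is $\mu$ by continuity.
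Thus $\ind_\nu(\omega_R)=\I_\Face(\varphi,\pp')+\mu$.
\end{proof}

\subsection{Hinge invariant}
\label{sec:4.2}
\begin{definition}
For anyon-free faces $\varphi_1$ and $\varphi_2$ of a preparable state $\psi$, we call
\[
 \I_\Hinge(\varphi_1,\varphi_2)=\I_\Face(\varphi_1,\pp)-\I_\Face(\varphi_2,\pp)
\]
the {\em hinge invariant}.
By Proposition~\ref{pump}, it does not depend on $\pp$.
\end{definition}
Suppose that the half-spaces $Y_1$ and $Y_2$ of these faces have non-parallel boundaries.
A {\em gapped hinge} between $\varphi_1$ and $\varphi_2$ is a termination of $\psi$ on the wedge $Y_1\cap Y_2$ which is asymptotic to $\varphi_j$ along the $j$-th boundary half-plane.
Its Hamiltonian is arbitrary.

\begin{theorem}\label{hinge}
If $\I_\Hinge(\varphi_1,\varphi_2)\ne0$, there is no gapped hinge between $\varphi_1$ and $\varphi_2$.
\end{theorem}
\begin{proof}
Let $\omega$ be a gapped hinge.
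The fluctuations of $\omega_\pp$ are confined to the boundary of the wedge.
We have $\alpha^{Y_1\cap Y_2}\approx\alpha^{Y_1}$ in $Y_2$, and the same with the indices exchanged.
So $\omega_\pp$ is asymptotic to $(\varphi_j)_\pp$ along the $j$-th half-plane.
Proposition~\ref{junction} gives $\I_\Face(\varphi_1,\pp)=\I_\Face(\varphi_2,\pp)$.
\end{proof}

\subsection{Correspondence}
\label{sec:4.3}
Let $G$ be a group of symmetries that preserve $\psi$.
On auxiliary and extra orbitals, we let $g$ move the sites, and apply a fixed complex conjugation if $g$ is antiunitary.
Any other extension would do as well.
Indeed, by (\ref{cov}), on-site symmetries that act only on these orbitals do not change $\I_\Face$.

Two $G$-invariant gapped states are {\em in the same $G$-phase} if, after stacking with $G$-invariant atomic states, they differ by the automorphism of a symmetric path with $g(F_x(s))=\varepsilon(g)F_{gx}(s)$ for all $g\in G$.
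By \cite[Theorem 3.2]{BTW25}, the ground states along a differentiable path of gapped systems are transported by the generator $\W(\partial_sh_x)$, up to sign.
So such a path stays in one $G$-phase if it is covariant under $\tau$ and $G$ and is $C^1$ uniformly in $x$.

\begin{theorem}\label{main}
Let $\psi$ be a $G$-invariant state with a preparation $\pp$.
There is a function $c\colon G\to M$ such that, for every anyon-free face $\varphi$ and every $g\in G$,
\begin{equation}\label{corr}
 \I_\Face(g\varphi,\pp)=\chi(g)\,\I_\Face(\varphi,\pp)+c(g).
\end{equation}
It satisfies $c(gg')=c(g)+\chi(g)c(g')$ and vanishes on scalars.
Its class $\I_\Bulk(\psi)\in H^1(G;M_\chi)$ does not depend on $\pp$, is additive under stacking, and depends only on the $G$-phase of $\psi$.
\end{theorem}
\begin{proof}
Let $g\pp$ be the preparation given by $g\ps_a$ and the path $\varepsilon(g)gF$, which generates $g\alpha g^{-1}$.
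Then $(g\varphi)_{g\pp}=g(\varphi_\pp)$, so $\I_\Face(g\varphi,g\pp)=\chi(g)\I_\Face(\varphi,\pp)$ by (\ref{cov}).
Proposition~\ref{pump} gives (\ref{corr}) with $c(g)=\mu(\pp,g\pp)$.
Since anyon-free faces exist, (\ref{corr}) determines $c$ and implies the cocycle identity.
A scalar can be extended to all orbitals as a gauge transformation, which fixes $\varphi$, so $c$ vanishes on it.

A change of $\pp$ adds a constant $\mu$ to $\I_\Face$, and hence adds the coboundary $(1-\chi(g))\mu$ to $c$.
Additivity follows by stacking faces and preparations.
For an invariant atomic state we may take $F=0$, and then $c=0$.

Finally, let $\psi'=\psi\circ\gamma$, where $\gamma$ is generated by a $G$-covariant symmetric path.
The reverse of this path followed by $\pp$ is a preparation $\pp'$ of $\psi'$, whose truncation to $Y$ is $(\gamma^Y)^{-1}\alpha^Y$.
If $\varphi$ is an anyon-free face of $\psi$ on $Y$, then $\varphi'=\varphi\circ\gamma^Y$ is one of $\psi'$.
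We have $\varphi'_{\pp'}=\varphi_\pp$ and $g(\varphi')=(g\varphi)'$.
So the two cocycles coincide.
\end{proof}

In class AII, $\I_\Bulk(\psi)=c$ is a homomorphism $G\to\Z_2$, and (\ref{corr}) reads
\[
 \I_\Hinge(g\varphi,\varphi)=c(g).
\]
We call $g$ {\em anomalous} if $c(g)\notin(1-\chi(g))M$.
This depends only on $\I_\Bulk(\psi)$.
In class A with $\chi(g)=-1$ it means that $c(g)$ is odd, and in all other cases it means that $c(g)\neq0$.

\begin{corollary}\label{chain}
Let $g$ be anomalous.
\begin{itemize}
\item[(1)] Every $g$-invariant face carries anyons.
\item[(2)] Let $\varphi_0,\dots,\varphi_k$ be anyon-free faces with $\varphi_k=g\varphi_0$, consecutive ones being non-parallel.
Then some consecutive pair admits no gapped hinge.
\end{itemize}
\end{corollary}
\begin{proof}
By (\ref{corr}), $\I_\Hinge(g\varphi,\varphi)\ne0$ for every anyon-free face $\varphi$.
This gives (1).
For (2), note that $\sum_j\I_\Hinge(\varphi_j,\varphi_{j-1})=\I_\Hinge(g\varphi_0,\varphi_0)$, and use Theorem~\ref{hinge}.
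\end{proof}

\begin{remark}
Suppose that a face $\varphi$ is periodic along its boundary plane.
A limit of its translates is then either a translate of $\varphi$, or a limit taken deep inside or far outside the half-space.
Limits of the last two kinds are anyon-free by Lemma~\ref{free}.
So if $\varphi$ carries anyons, then $\varphi$ itself has a non-trivial localized excitation.
\end{remark}

\subsection{Finite crystals}
\label{sec:4.4}
Let $h$ be a $\tau$-invariant interaction that is periodic under a sublattice of finite index.
In this subsection, we assume that $h$ has exactly one ground state $\psi$, that $(\psi,h)$ is gapped, and that $\psi$ is preparable.

\begin{lemma}\label{auto}
Let $(\omega_R,h_R)$ be a bounded family of gapped systems with $\delta_{h_R}\approx\delta_h$ in regions $Y_R$, uniformly in $R$.
Then $\omega_R\approx\psi$ in $Y_R$, uniformly in $R$.
\end{lemma}
\begin{proof}
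Call $\dist(x,Y_R^c)$ the depth of $x$.
Any limit of states $\omega_R$, seen from points of the period lattice whose depth tends to infinity, is a ground state of $h$ and hence equals $\psi$.
Now stack all the systems with $\psi_a$ and compose them with $\alpha$, so that $\psi$ becomes the atomic state $\psi_0$.
Let $\kappa(d)$ be the supremum of $\omega_R(n_x)$ over all $R$ and all $x$ of depth at least $d$.
The elements $\alpha(n_x)$ seen from $x$ form a relatively compact set, so the first observation gives $\kappa(d)\to0$.

Let $x$ have depth at least $d$.
Let $N$ and $N_R$ be the element $\overline{n_x}$ computed with $h$ and with $h_R$, for a common filter.
The first identity in the proof of Lemma~\ref{duhamel} and (L2) give $\|N-N_R\|=O(d^{-\infty})$.
For $r\le d/2$, let $\Pi$ be the projection on which $n_y=0$ for all $|y-x|\le r$.
For $A$ supported in this ball, $\Pi A\Pi=\psi_0(A)\Pi$.
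Since $N$ annihilates the GNS vector of $\psi_0$, approximating $N$ by $E_{x,r}N$ gives $\|N\Pi\|=O(r^{-\infty})$.
By (\ref{filter}) for $\omega_R$,
\[
 \omega_R(\Pi)\,\omega_R(n_x)=\omega_R(N_R\Pi)=O(r^{-\infty}).
\]
On the other hand, $1-\omega_R(\Pi)\le C(1+r)^3\kappa(d/2)$.
For large $d$, take the largest $r\le d/2$ for which this bound is at most $1/2$.
We obtain $\kappa(d)\le C_n(\kappa(d/2)^2+d^{-n})$ for every $n$.
As $\kappa\to0$, this gives $\kappa(d)\le2^{-n-1}\kappa(d/2)+C_nd^{-n}$ for large $d$, and so $\kappa(d)=O(d^{-\infty})$.

Finally, take $r=d/2$.
For $A$ supported in the ball, we have $|\omega_R(A)-\psi_0(A)|\le3\|A\|(1-\omega_R(\Pi))^{1/2}=O(d^{-\infty})\|A\|$.
A general $A$ is approximated by $E_{x,r}A$.
\end{proof}

Let $g$ be a symmetry of $\psi$ whose isometry fixes a point $o$.
Let $D$ be a convex polytope with $0$ in its interior, invariant under the linear part of $g$, and put $D_R=o+RD$.
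A family of {\em crystal Hamiltonians} is a family $H_R=\sum_{x\in D_R}h_{R,x}$ of operators on the Fock spaces of $D_R\cap\Lambda$ with the following properties.
The interactions $h_R$ are $\tau$-invariant and have uniform bounds, $H_R$ is $g$-invariant, and $\delta_{h_R}\approx\delta_h$ in $D_R$ uniformly.
Nothing else is assumed near the boundary.
The {\em gap} of $H_R$ is the difference of its two lowest eigenvalues, counted with multiplicity.
We extend states of the crystal to $\A$ by leaving the other sites empty.
We can now state our main theorem.

\begin{theorem}\label{crystal}
Suppose that $g$ is anomalous, and that the gap of $H_R$ is bounded away from zero along a sequence $R\to\infty$.
Let $\omega_R$ be the ground states.
Then, for every interior point $p$ of every facet of $D$, every limit of $\omega_R$ seen from sites $p_R=Rp+O(1)$ carries anyons.
\end{theorem}
\begin{proof}
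The ground states are non-degenerate, so they are invariant under the gauge group, $\tau$ and $g$.
With $h_{R,x}=q_x$ outside $D_R$, they form a bounded sequence of gapped systems.
By Lemma~\ref{auto} they are terminations of $\psi$ on $D_R$, with uniform constants.
So the fluctuations of $(\omega_R)_\pp$ are uniformly confined to $R\,\partial D$.

Suppose that a limit seen from $p_R$ is anyon-free.
Pass to a subsequence along which the states, the interactions, the regions $D_R$ and the preparations $\pp$ and $g\pp$ converge, both seen from $p_R$ and seen from $gp_R$.
We may also assume that $g$, composed on the right with the translation by $p_R$ and on the left with the translation by $-gp_R$, converges to a symmetry $g_\infty$.
The limit of $\omega_R$ seen from $gp_R$ is the image under $g_\infty$ of the limit seen from $p_R$.
So both are anyon-free faces of the corresponding limits of $\psi$.

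Let $i(p_R,\pp)$ be the index, for the outward normal, of the limit of $(\omega_R)_\pp$ seen from $p_R$.
Define $i(gp_R,\pp)$ and $i(gp_R,g\pp)$ in the same way.
By (\ref{cov}) and by both assertions of Proposition~\ref{pump},
\[
 i(gp_R,g\pp)=\chi(g)\,i(p_R,\pp),\qquad i(gp_R,\pp)=i(gp_R,g\pp)+c(g).
\]
We claim that $i(gp_R,\pp)=i(p_R,\pp)$.
Let $p'$ be the image of $p$ under the linear part of $g$.
If $p'=p$, then $gp_R-p_R$ is bounded, and the two walls are translates of each other.
If $p'\ne p$, there is a map from the sphere $\partial D$ to $\R^2$ whose only zeros are $p$ and $p'$, and which is affine near them with opposite orientations.
Extend it to a map $\Psi$ as in Lemma~\ref{sumrule}, with $\Psi_1=-1$ outside a compact set.
That lemma, with $\Sigma=\partial D$, proves the claim.

It follows that $c(g)=(1-\chi(g))\,i(p_R,\pp)$, so $g$ is not anomalous.
\end{proof}

\begin{remark}
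Suppose that, away from the hinges, $H_R$ agrees near one facet with a periodic half-space Hamiltonian whose only ground state is gapped and invertible.
The limits on that facet are then anyon-free.
So if $g$ is anomalous, the gap of $H_R$ tends to zero, whatever the symmetric interactions on the hinges, corners and remaining facets may be.
\end{remark}

\section{Parity Formula and Examples}
\label{sec:5}
In this section, we compute the invariants for band insulators.
By Theorem~\ref{main}, the values of $\I_\Bulk$ found here hold throughout their interacting phases.
We refine $\Lambda$ by adding empty sites when convenient, which changes no index.

\subsection{Layers and spectral flow}
\label{sec:5.1}
Let $P$ be a projection on $l^2(\Lambda;V)$ that commutes with $\Theta$ and has kernel $O(|x-y|^{-\infty})$.
Its quasi-free state $\omega_P$ is gapped for the second quantization of $1-2P$.
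It is invertible, and hence anyon-free.
Indeed, rotating the range of $P^\perp=1-P$ from the second summand to the first is a symmetric path from $P\oplus P^\perp$ to $1\oplus0$.

Suppose that two periodic projections $P$ and $P'$ have isomorphic Bloch bundles, compatibly with $\Theta$ and some further symmetries.
A smooth isomorphism gives a partial isometry $v$ with rapidly decaying kernel from $P\oplus0$ to $0\oplus P'$.
The path $\exp(\frac\pi2s(v-v^*))$ then shows that $\omega_P$ and $\omega_{P'}$ are in the same phase for those symmetries.
In particular, $\omega_P$ is preparable if its Bloch bundle is trivial, compatibly with $\Theta$.

\begin{lemma}\label{layer}
Let $P$ be supported on a lattice plane and periodic along it.
In class A, the index of the wall $\omega_P$ is the Chern number of $P$, up to a universal sign.
In class AII, if $P=P_\uparrow\oplus\Theta P_\uparrow\Theta^{-1}$ with respect to a splitting $V=V_\uparrow\oplus\Theta V_\uparrow$, then the index is the Chern number of $P_\uparrow$ modulo $2$.
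\end{lemma}
\begin{proof}
We work in the plane, and take coordinate half-planes for $X$ and $Z$.
All the operators in Sect.~\ref{sec:3.2} are quadratic up to constants, so $\rho^{X,Z}$ is induced by a one-particle unitary $u$.
The filter sends $1_X$ to $T=P1_XP+P^\perp1_XP^\perp$.
The kernels of $T-1_X$ and $e^{2\pi iT}-1$ decay rapidly away from the line $\partial X$, and that of $[P,1_Z]$ decays rapidly away from $\partial Z$.
Modulo compact operators, the generator of $u$ is therefore $1_ZT+(1-1_Z)1_X$, and
\[
 u\equiv1+1_Z(e^{2\pi iT}-1),\qquad PuP+P^\perp\equiv1+1_Z(e^{2\pi iP1_XP}-1)1_Z .
\]
The Fredholm index of the last operator is the Chern number of $P$, up to a universal sign (\cite[Appendix C]{Ki06}, \cite{FSSWY20}).

Let $P'=uPu^*$, $E=\Ran P\cap\Ker P'$ and $E'=\Ran P'\cap\Ker P$.
We use the following standard fact \cite{CHO82}.
The quasi-free state of a projection $P'$ is a vector state for $\omega_P$ exactly when $P'-P$ is Hilbert--Schmidt, and its charge is then the index $\dim E'-\dim E$ of the pair.
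This number is minus the Fredholm index of $PuP+P^\perp$, which settles class A.

In class AII, $\Theta'=u\Theta$ squares to $-1$ and exchanges $P$ with $P'$, and so $E$ with $E'$.
On $(E\oplus E')^\perp$ we have $\|P-P'\|<1$.
There the operators $2P-1+s(P'-P)$, $0\le s\le1$, are invertible.
Their positive spectral projections form a path, continuous in the Hilbert--Schmidt norm, from the projection onto $\Ran P\ominus E$ to a $\Theta'$-invariant projection.
The quasi-free state of the latter is a vector $\eta$ of charge $-\dim E$, and $U\TT\eta$ is a multiple of $\eta$.
Hence $(U\TT)^2\eta=\eta$.
Since $(U\TT)^2=\epsilon(-1)^Q$, we get $\epsilon=(-1)^{\dim E}$.
Finally, $u$ preserves the two summands and $\Theta'$ exchanges them, so $\dim E=\dim E_\uparrow+\dim E'_\uparrow$.
By the class A case, this is the Chern number of $P_\uparrow$ modulo $2$.
\end{proof}

With the Pauli matrices $\sigma_j$, let
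\[
 H_1(k)=\sin k_1\,\sigma_1+\sin k_2\,\sigma_2+(\cos k_1+\cos k_2-1)\sigma_3
\]
be the 2-D Hamiltonian used in \cite[Example 4.2]{Ha18}.
Its Chern number is $\pm1$, and it has the inversion symmetry $\sigma_3$.
A {\em standard layer} is $H_1$ or $-H_1$ in class A, and $H_1\oplus\Theta H_1\Theta^{-1}$ in class AII.

Now let $H$ be a periodic finite range Hamiltonian on $l^2(\Z^3;V)$.
Let $Y_1\cap Y_2$ be a wedge whose hinge is the third coordinate axis.
Assume the spectral gap condition of \cite{Ha18}: the compressions of $H$ to $Y_1$ and $Y_2$ are invertible.
The compression to the wedge is then a loop $H^{1,2}(t)$, $t\in\R/2\pi\Z$, of self-adjoint Fredholm operators.
Let $\mathrm{sf}(H)\in M$ be its spectral flow in class A, and its spectral flow over $[0,\pi]$ modulo $2$ in class AII.
We assume that the bulk state is preparable.
In class A this is automatic, since the Bloch bundle is trivial by \cite[Proposition 3.4]{Ha18}.

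\begin{proposition}\label{flow}
The Fermi states $\varphi_1$ and $\varphi_2$ of the two half-spaces are anyon-free faces, and $\I_\Hinge(\varphi_1,\varphi_2)=\pm\,\mathrm{sf}(H)$.
The sign depends only on the orientation conventions.
\end{proposition}
\begin{proof}
We extend all compressions by the identity on the remaining sites.
Suppose that two invertible finite range Hamiltonians coincide in a region.
By the Combes--Thomas estimate, their Fermi projections decay exponentially, and they agree up to an error that is exponentially small in the depth.
For $A$ of finite support, differentiating Wick's formula along the segment from $P$ to $P'$ gives $|\omega_P(A)-\omega_{P'}(A)|\le4\|A\|\sum|P_{ab}-P'_{ab}|$, where $a$ and $b$ run over the orbitals in the support.
So the two states agree in that region, in the sense of Sect.~\ref{sec:2.1}.
This proves the first assertion.

Choose a coordinate half-plane $S_3$ that is bounded by the hinge and different from the two faces.
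On new orbitals, put standard layers compressed to $S_3$, with total edge spectral flow $-\mathrm{sf}(H)$.
This is possible by the bulk-edge correspondence \cite{Hat93,KRS02}.
The resulting loop $L(t)$ has flow zero in $M$.
We claim that a perturbation at the hinge makes it invertible.

Lift the negative spectral projections of $L(t)$ from the Calkin algebra to a continuous path of projections $\Pi(t)$ with $\Pi(0)=1_{L(0)<0}$.
Up to sign, the index of the pair $(\Pi(t),1_{L(t)<0})$ is the spectral flow over $[0,t]$.
Two projections with compact difference and index zero are connected through compact perturbations.
So in class A we can arrange that $\Pi(2\pi)=\Pi(0)$.
In class AII we can arrange that $\Pi(\pi)$ is $\Theta$-invariant, and we put $\Pi(-t)=\Theta\Pi(t)\Theta^{-1}$.
Let $B=\max(|L|,b)^{1/2}$ with $b>0$ small.
Then $B(1-2\Pi)B$ is invertible and differs from $L$ by a loop of compact operators.
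Approximate this loop by a self-adjoint, $\Theta$-symmetric trigonometric polynomial with finitely supported coefficients.
This proves the claim.

Let $\omega$ be the Fermi state of the perturbed Hamiltonian.
Proposition~\ref{junction} applies to $(\omega\otimes\psi_a)\circ\alpha^{Y_1\cap Y_2}$ with $m=3$.
It shows that $\I_\Hinge(\varphi_1,\varphi_2)$ equals the index of the added layers up to a sign given by the orientations.
Lemma~\ref{layer} completes the proof.
\end{proof}

\begin{example}\label{stack}
Let $\gamma_1,\gamma_2,\gamma_3$ be a basis of a lattice.
Place a standard layer parallel to $\gamma_1$ and $\gamma_2$ through each point $m\gamma_3$, $m\in\Z$, with alternating signs in class A.
The Bloch bundle of two adjacent layers is trivial.
In class AII this holds because it has the form $\mathcal E\oplus\Theta\mathcal E$, where $\mathcal E$ has Chern number zero.
So we obtain a preparation $\pp$ by treating each pair of layers $(2m,2m+1)$ separately.

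Keeping the layers on one side of a parallel plane gives an anyon-free face.
If the plane cuts no pair, then $\I_\Face=0$.
If it cuts a pair, we switch off the terms of that pair in $\alpha^Y$ continuously.
One layer remains, and $\I_\Face=\pm1$ by Lemma~\ref{layer}.
The inversion $I$ about $0$ maps the face $\{m\le-1\}$ to the face $\{m\ge1\}$.
Hence $c(I)=\pm1$, and $I$ is anomalous in both classes.
In class A, this is a model with chiral hinge states.

In class AII, the same count gives $c(\gamma_3)=1$ and $c(\gamma_1)=c(\gamma_2)=0$ for the translations.
If all layers are shifted by $\gamma_3/2$, these three values are unchanged, and $c(I)=0$.
\end{example}

\subsection{Helical phases}
\label{sec:5.2}
From now on we work in class AII.
Let $P$ be periodic under a lattice $\Gamma$ with basis $\gamma_1,\gamma_2,\gamma_3$.
Suppose that $P$ commutes with an inversion $I$ about $0$, where $I^2=1$ and $I$ conjugates each translation to its inverse.
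We label the eight inversion invariant momenta by $b\in\{0,1\}^3$, where $e^{ik\cdot\gamma_j}=(-1)^{b_j}$.
Let $n(b)$ be the number of occupied Kramers pairs of odd parity at $b$, and set
\[
 z(P)=\sum_bn(b)\in\Z_4,\qquad z_j(P)=\sum_{b:\,b_j=1}n(b)\in\Z_2 .
\]
The strong index of $P$ is $z(P)$ modulo $2$, and the $z_j(P)$ are its weak indices \cite{FK07}.
The element $z(P)$ is the $\Z_4$ indicator of \cite{KPVW18}, up to a sign convention.

\begin{theorem}\label{parity}
The following hold.
\begin{itemize}
\item[(1)] If $z(P)$ is even, then $\omega_P$ is preparable, $c(I)=z(P)/2$ and $c(\gamma_j)=z_j(P)$.
\item[(2)] For any $P$, the element $(z,z_1,z_2,z_3)\in\Z_4\times\Z_2^3$ depends only on the phase of $\omega_P$ among interacting states with the symmetries $\Gamma$ and $I$.
\end{itemize}
\end{theorem}
\begin{proof}
(1) The operator $\Theta I$ makes the Bloch bundle a bundle of quaternionic vector spaces over $\T^3$, of rank $r$ say.
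It is equivariant for $k\mapsto-k$ through $I$.
The pair $(r,n)$ determines this bundle up to isomorphism.
Indeed, isomorphisms over the eight fixed points extend equivariantly over the free cells, because these have dimension at most three and $Sp(r)$ is $2$-connected.

Write $n$ as an integer polynomial of degree at most one in each $b_j$.
Then $z(P)$ is even exactly when the coefficient of $b_1b_2b_3$ is even.
Consider the following models, all with $r=1$.
\begin{itemize}
\item Atomic states on $\Gamma$ or $\Gamma+\gamma_j/2$, with $n=0$, $1$ or $b_j$.
They have $z=z_1=z_2=z_3=0$.
\item The layers of Example~\ref{stack}, with $n=a:=(1-b_1)(1-b_2)$, and those obtained by permuting the basis.
The first has $(z,z_1,z_2,z_3)=(2,0,0,1)$.
\item The layers shifted by $\gamma_3/2$, with $n=a+b_3-2ab_3$.
They have $(z,z_1,z_2,z_3)=(0,0,0,1)$.
\end{itemize}
By Example~\ref{stack}, the assertion holds for all of them.
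Their pairs $(r,n)$ generate the group of all pairs with even $z$.
So $P\oplus P_1$ and $P_2$ have isomorphic bundles for some direct sums $P_1$ and $P_2$ of these models.
Creating $\omega_{P_1}$ on auxiliary orbitals and then using a preparation of $\omega_{P_2}$, we see that $\omega_P$ is preparable.
The formulas follow from the additivity in Theorem~\ref{main}.

(2) Suppose that $\omega_P$ and $\omega_{P'}$ are in the same phase.
Applying (1) to $P\oplus P$ and $P'\oplus P'$ gives $z(P)\equiv z(P')$ modulo $2$.
We can then apply (1) to $P\oplus P$ and $P'\oplus P$.
\end{proof}

Thus inversion is anomalous in the whole interacting phase of a band insulator with $z=2$, such as the band model of bismuth \cite{Sch18b}.
Theorem~\ref{crystal} applies to every periodic Hamiltonian with a unique gapped ground state in that phase.
The next construction uses the doubled strong topological insulator of \cite{KPVW18}.

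\begin{theorem}\label{all}
For every space group $G$ and every homomorphism $G\to\Z_2$, there is a $G$-invariant preparable band insulator of spin-$\frac12$ fermions whose bulk invariant is this homomorphism.
\end{theorem}
\begin{proof}
For a suitable origin and a fine enough lattice $\Lambda$, we have $G\subset\Lambda\rtimes O(\Lambda)$, where $O(\Lambda)$ is the finite group of linear isometries of $\Lambda$.
Let $N\subset\Lambda$ be a finite $O(\Lambda)$-invariant generating set.
On $V=\C^2\otimes\C^2$, put
\[
 H_D(k)=\sum_{v\in N}\sin(k\cdot v)\,(v\cdot\sigma)\otimes\sigma_1+\Bigl(\sum_{v\in N}(1-\cos(k\cdot v))-m\Bigr)1\otimes\sigma_3 .
\]
Time reversal is $i\sigma_2\otimes1$ times complex conjugation.
Rotations act on the first factor through $SU(2)$, and inversion acts by $1\otimes\sigma_3$.
These are symmetries of $H_D$.
The action is defined up to sign, which is enough because $c$ vanishes on scalars.

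The two terms of $H_D$ anticommute.
For small $m>0$, the second vanishes only at small $k\ne0$, where the first does not.
So $H_D$ is invertible.
Its Fermi projection $P_D$ has $n(0)=0$, and $n(b)=1$ for $b\ne0$.

The projection $P_D\oplus P_D$ has the further on-site symmetry $\varrho=1\oplus(-1)$.
The sum of the $n(b)$ is $7+7$ for the inversion $I$, and $7+1$ for the inversion $I\varrho$.
By Theorem~\ref{parity}, the state is preparable, $c(I)=1$ and $c(I\varrho)=0$.
Hence $c(\varrho)=1$.
For a homomorphism $s\colon G\to\Z_2$, let $g$ act by $g\varrho^{s(g)}$.
The bulk invariant of this action is $c|_G+s$, which runs through all homomorphisms as $s$ does.
\end{proof}

\begin{corollary}\label{strong}
Let $P$ be a periodic band insulator with non-trivial strong index.
Then every face of $\omega_P$, or of an interacting state in its phase, carries anyons.
No spatial symmetry of the face is required.
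\end{corollary}
\begin{proof}
Faces are transported within a phase as in the proof of Theorem~\ref{main}, so it suffices to consider $\omega_P$.
In class AII, a Bloch bundle over $\T^3$ is trivial if its strong and weak indices vanish \cite{DG15}.
The weak indices can be cancelled by adding the layers of Example~\ref{stack}.
As in Theorem~\ref{parity}, it follows that every band insulator with trivial strong index is preparable.

For a band insulator $P'$, let $t(P')$ be the value $c(\varrho)$ for $P'\oplus P'$.
It is additive in $P'$.
If $\omega_{P'}$ has an anyon-free face $\varphi$, then $\varphi\otimes\varphi$ is an anyon-free $\varrho$-invariant face, and so $t(P')=0$ by Corollary~\ref{chain}.
This applies to the preparable state of $P\oplus P_D$.
Hence $t(P)=t(P_D)=1$, and $\omega_P$ has no anyon-free face.
\end{proof}

\end{document}
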